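# A proof of the disordered-free-moment phase in site-diluted dimer antiferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vacancies in a gapped dimer antiferromagnet release free moments. Simulations indicate that a weak field turns these moments into a gapless state without magnetic order, a magnetic Bose glass. Here we prove this for the microscopic spin-1/2 Heisenberg model with weak inter-dimer coupling $J'\ll J$. Outside a set of fields of measure at most $J(J'/J)^{2-\eta}$, with $\eta>0$ arbitrary, the ground state is unique in the thermodynamic limit and all correlations decay exponentially. This holds in any dimension and, for the planar model, at every dilution $p$. As $p\to0$ the exceptional set shrinks faster than any power of $p$. The planar model is nevertheless gapless, and its magnetization strictly increasing, for all $0<h<2J'$.

---

Weakly coupled antiferromagnetic dimers form a gapped singlet state. A vacancy breaks one singlet and leaves a free moment (FM). The FMs interact through the surrounding singlets and are expected to order in zero field [1]. Yu, Roscilde and Haas [2] found by quantum Monte Carlo that a very small field removes this order without opening a gap. They called the result the *disordered-free-moment* (DFM) phase and identified it with a Bose glass [3]. Later simulations mapped its phase diagram and explained its magnetization pseudo-plateaus by cluster statistics [4]. Magnetic Bose glasses have been observed [5], while their critical theory remains unsettled [6].

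In two and more dimensions, the evidence for such a phase is numerical or rests on rare-region arguments [7]. Those arguments explain the missing gap, but do not exclude order carried by tunneling between rare regions. Localization theorems for particle-conserving spin and boson models concern one dimension [8]. In higher dimensions there are proofs of disorder in the random transverse-field Ising model [9] and of discrete symmetry breaking in gapless magnets [10]. To our knowledge, no Bose glass of interacting particles has been established for $d\ge2$.

In this paper we prove that the DFM phase exists. We combine disagreement percolation [11] (see [12] for a related quantum swap argument) with the multiscale scheme of Ref. [9]. That scheme decouples a rare region at a finite cost and relies on correlation inequalities. Neither tool is available here, where the magnetization is conserved. Lemmas 4 and 5 replace them.

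We consider the spin-1/2 Hamiltonian

$$H=J\sum_{\text{dimers}}\epsilon_i\epsilon_j\,\mathbf S_i\cdot\mathbf S_j+J'\sum_{\text{weak}}\epsilon_i\epsilon_j\,\mathbf S_i\cdot\mathbf S_j-h\sum_i\epsilon_iS^z_i ,\tag{1}$$

where independently $\epsilon_i=0$ with probability $p\in(0,1)$ and $\epsilon_i=1$ otherwise. One dimer occupies each *cell* $x\in\mathbb Z^d$. The weak bonds form a translation-invariant pattern joining cells at sup-distance one, with at most $z$ per site. The undiluted graph is connected and bipartite. We assume $(z-1)p(1-p)\le3/4$, which holds for every $p$ if $z\le4$.

The *planar model* of Ref. [2] has $d=2$ and $z=3$. It lives on the square lattice, with coupling $J$ from each site of one sublattice to its right neighbor and $J'$ on all other bonds.

Set $J=1$, $\lambda=J'/J$, $M=\sum\epsilon_iS_i^z$, and take $0\le h\le1/2$. Write $B(x,r)$ for the cube of radius $r$, and $U^{+r}$ for the $r$-neighborhood of a set of cells or times. A *sample* is a finite piece of the system, with open or sublattice-preserving periodic boundaries. It *contains* $U$ if all bonds touching $U$ are those of the infinite system. The open sample on $W$ is $H_W$.

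**Theorem 1.** *Fix $0<\eta<1$ and let $\lambda\le\lambda_0(d,z,\eta)$. There is a nonrandom set of fields $\mathcal E$, of measure $|\mathcal E|\le\lambda^{2-\eta}$, such that the following holds for $h\notin\mathcal E$. Each cell has a random radius $R_x$ with $\mathbb P(R_x>r)\le c(\lambda,p)\,r^{-3d}$. Let $r\ge R_x$, and let $\psi,\psi'$ be any ground states of two samples containing $B(x,2r)$. If $O$ acts on $n$ spins in $B(x,r/4)$, and $O'$ on $n'$ spins of the first sample outside $B(x,2r)$, then*

$$\big|\langle OO'\rangle_\psi-\langle O\rangle_{\psi'}\langle O'\rangle_\psi\big|\le2^{\,n+n'+1}\|O\|\,\|O'\|\,e^{-r/2}.\tag{2}$$

*If moreover $p\le p_0(\lambda)$, one can take $|\mathcal E|\le\exp(-p^{-\kappa})$, with $\kappa=\kappa(d)>0$.*

Taking $O'=1$ shows that the thermodynamic limit exists and is unique. Taking $\psi'$ with definite $M$ shows that transverse correlations decay exponentially, and that their disorder average is $O(|i-j|^{-3d})$. The averaged transverse structure factor of a periodic $L^d$ sample is therefore bounded, and the staggered magnetization is $m_s=O(L^{-d/2})$.

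The FMs respond over a field range of order $J'$, and $\mathcal E$ occupies a fraction $O(\lambda^{1-\eta})$ of it. An ordered interval $0<h<h_{\rm DFM}$ must lie in $\mathcal E$. Hence $h_{\rm DFM}\le J(J'/J)^{2-\eta}$, and $h_{\rm DFM}\le J\exp(-p^{-\kappa})$ at small $p$. In both limits this is far below the mean coupling $pJ'$ used in Ref. [2] as the scale for the loss of order.

To prove the theorem we use a world-line expansion [13]. Below, $C$ denotes constants depending only on $d,z,\eta$, and $\lambda$ is small. After rotating one sublattice by $\pi$ about the field axis, a bond $b=ij$ has

$$\mathbf S_i\cdot\mathbf S_j=\tfrac34-\tfrac12X_b-N_b .$$

Here $X_b$ exchanges the two spins and $N_b$ projects onto antiparallel spins. Thus $e^{-t(H-E_0)}$ is a positive sum over *histories*. A history consists of spin trajectories and Poisson *vertices*, weighted by $\exp(h\int M\,dt)$ and a constant. The $N_b$ vertices have intensity $J_b$. We split the $X_b$ vertices into *opening*, *closing* and *plain* ones, with intensities $\lambda^2$, $\lambda^2$ and $J_b/2-2\lambda^2$.

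A *network* consists of finitely many samples, called replicas. Each evolves with its own $H-E_0$ during an interval with integer ends, and is idle otherwise. Finitely many *insertions* act at integer times. These are matrices with nonnegative entries and norm at most one, acting on chosen spins of any replicas. The initial and final states are nonnegative unit vectors. The resulting measure $\mu$ on histories has total mass at most one.

Each event below concerns two replicas and is determined by their histories in a *domain* $U\times I$. A family of events is *admissible* if its domains are disjoint and, for each event, the two replicas contain $U$, run throughout $I$, and have no insertion in $U\times I$. A class of events *has weights* $w$ if

$$\mu(A_1\cap\dots\cap A_n)\le w(A_1)\cdots w(A_n)\tag{3}$$

for every network and every admissible family from the class. This property is our substitute for independence.

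Now superimpose the histories of two replicas. A *twin* is an opening vertex followed by a closing vertex on the same bond, within one interval $(n,n+1)$, with no other vertex touching that bond's sites in between. A twin applies the same permutation to both replicas: the exchange if its vertices lie in different replicas, and the identity otherwise. All other vertices are *single*.

Cut the time line of each site at the vertices, and discard the pieces inside twins. A remaining segment is *active* if the replicas differ on it. Its charge is then $S^z_{(1)}-S^z_{(2)}=\pm1$. Join all active segments ending at the same single vertex. At a twin, join each incoming active segment only to its image under the permutation. This defines *paths* and *clusters* in any time window with integer ends. The total charge of a cluster is the same at all integer times of the window.

To *swap* a cluster, exchange the two replicas' spins on its segments, and move each adjacent single vertex to the other replica. Twins stay in place. The new history is consistent, has the same clusters, and has the same weight, since the field sees only the sum of the two magnetizations. At each end of the window the swap acts as a permutation matrix $F_U$, exchanging the replicas on a set $U$ of sites.

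We also *swap a cube* $S$. This moves all single vertices and twins touching $S$ to the other replica, and swaps every cluster that meets $S$ or ends at one of them. It is again a weight-preserving involution, and it exchanges the two complete histories on $S$.

We next classify the disorder. Put

$$\alpha=8d,\qquad q=4d\alpha^2,\qquad K=2\alpha^2,\qquad L_{k+1}=L_k^\alpha,\qquad T_k=2^{\sqrt{L_k}} .$$

An *FM cluster* is a connected set of spins whose dimer partners are vacant. It is *large* if it contains a self-avoiding path of $\rho$ sites, and *small* otherwise. The two bounds on $|\mathcal E|$ come from two choices:

- (A) $\rho=\lceil(\log\log\lambda^{-1})^2\rceil$ and $L_0=\lceil\log\lambda^{-1}\rceil^4$.
- (B) $\rho=1$, and $L_0$ is the largest perfect square with $L_1^{q+d+1}\le1/p$. We take $p$ so small that $L_0\ge\log^4\lambda^{-1}$.

A *level crossing* of a sample is a kink of its ground-state energy $E_0(h)$. There are at most as many as there are spins. If none lies within $\varepsilon$ of $h$, the ground states share one value $M_0$, and every state with $M\ne M_0$ costs at least $\varepsilon$. This follows by comparing energies at $h\pm\varepsilon$.

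For $k=0,1$, a cell $x$ is *$k$-good* if no large FM cluster meets $B(x,2L_k)$. For $k\ge1$, it is *$(k+1)$-good* if both of the following hold:

- (G1) For $j=k-1$ and $j=k$, the cube $B(x,2L_{k+1})$ does not contain $K+1$ cells that are $j$-bad and at mutual distances above $6L_j$.
- (G2) No $H_W$, with $W\subset B(x,2L_{k+1})$ a cube, has a level crossing within $e^{-L_{k-1}/4}$ of $h$.

Being $k$-good depends only on the vacancies in $B(x,3L_k)$. Under (G1), the $j$-bad cells are covered by $K$ cubes of radius $6L_j$. Repeatedly merging nearby cubes gives at most $K$ covering *$j$-cubes*, of radius at most $CL_j$ and at mutual distances above $20L_j$.

**Lemma 1.** *Outside a set of fields of measure $e^{-L_0/5}$, one has $\mathbb P(x\text{ is }k\text{-bad})\le L_k^{-q}$ for all $k$.*

*Proof.* A given path of $\rho$ sites consists of FMs with probability at most $[p(1-p)]^\rho$. For $k=0,1$ the probability is thus at most $CL_1^d(3/4)^\rho$ in case (A), and $CL_1^dp$ in case (B). Both suffice.

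The probability that (G2) fails, integrated over $h$, is at most $CL_{k+1}^{2d+1}e^{-L_{k-1}/4}$. Remove the fields where this probability exceeds $L_{k+1}^{-q}/2$. By Markov's inequality, their measures sum to at most $e^{-L_0/5}$.

Inductively, a cell is $j$-bad with probability at most $L_{k-1}^{-q}=L_{k+1}^{-4d}$ for $j=k-1,k$. By independence, (G1) fails with probability at most $2(CL_{k+1}^{-3d})^{K+1}\le L_{k+1}^{-q}/2$. ∎

In case (A) we also remove all fields within $\lambda^{2-\eta/2}$ of a level crossing of a small FM cluster. Such a cluster has at most $s=C\rho^d$ sites, and there are at most $2^s=\lambda^{-o(1)}$ shapes. The removed fields form $\mathcal E$, which obeys the bounds of Theorem 1. From now on $h\notin\mathcal E$.

For a cell $x$, an integer $n$ and a set of cells $D$, a *$k$-crossing* is the following event. Some path lying in $D$ starts in cell $x$ during $[n,n+1]$, and reaches either distance $L_k$ from $x$ or one of the times $n\pm T_k$. We assign it the domain

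$$(D\cap B(x,L_k))^{+\sqrt{L_k}}\times[n-2T_k,\,n+2T_k].$$

If $D$ is not specified, it is $\mathbb Z^d$. The core of the proof is the statement

$$(\mathrm P_k)\qquad k\text{-crossings from }k\text{-good cells have weights }u_k=e^{-\gamma_kL_k},\quad1\le\gamma_k\le2 .$$

The first two scales rest on an energy inequality. Call intact dimers and FM clusters *atoms*, and call bonds between different atoms *links*. Every link has an end on an intact dimer. An atom $a$ has $|a|$ spins, internal Hamiltonian $H_a$ and ground-state energy $e_a$.

**Lemma 2.** *If a sample contains a set $\mathcal S$ of atoms and all dimers linked to them, then*

$$H-E_0\ge\sum_{a\in\mathcal S}\Big[\tfrac12(H_a-e_a)-C|a|\lambda^2\Big].\tag{4}$$

*Proof.* Add to $\mathcal S$ the dimers linked to its FM clusters, obtaining $\mathcal S'$. Assign each link touching $\mathcal S'$ to an adjacent dimer $a\in\mathcal S'$, and let $V_a$ be the sum of the links assigned to $a$. Then $H=\sum_{\mathcal S'}H_a+\sum V_a+H_{\rm rest}$.

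The singlet projector $\Pi_a$ satisfies $\Pi_aV_a\Pi_a=0$. A product trial state therefore gives $E_0\le\sum_{\mathcal S'}e_a+E_0(H_{\rm rest})$. Also, in any state $\psi$,

$$|\langle V_a\rangle|\le3\|V_a\|\,\|(1-\Pi_a)\psi\|\le\tfrac14\langle1-\Pi_a\rangle+C\lambda^2 .$$

Since $H_a-e_a\ge\frac12(1-\Pi_a)$ for a dimer, summing gives (4). ∎

**Lemma 3.** *$(\mathrm P_0)$ and $(\mathrm P_1)$ hold with $\gamma_0=\gamma_1=2$.*

*Proof.* A dimer has gap $\Delta_a\ge1/2$. For a small FM cluster, consider $\exp\sum_b(X_b/2+N_b)$ in a sector of fixed $M$. Any two configurations are joined by at most $s^2$ exchanges, so its entries lie between $c_-=e^{-Cs^3}$ and $c_+=e^{Cs}$. Hopf's inequality [14] bounds the ratio of the second to the first eigenvalue by $(c_+-c_-)/(c_++c_-)$. The gap within the sector is thus at least $\lambda e^{-Cs^3}=\lambda^{1+o(1)}$. With the choice of $\mathcal E$, this gives $\Delta_a\ge\lambda^{2-\eta/2}$.

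Let $\phi$ be the ground state of an atom. The state $\phi\otimes\phi$ has probability $\sum_\sigma\phi(\sigma)^4\ge2^{-|a|}$ on equal configurations. On the subspace where two replicas differ on $a$, their two copies of $H_a-e_a$ therefore sum to at least $\Delta_a2^{-|a|}$.

Restricting histories to such subspaces compresses the Hamiltonian to them. By (4), forcing a disagreement on $a$ for a time $t$ costs a factor $e^{-\nu_at}$ in norm. Here $\nu_a\ge1/20$ for dimers and $\nu_a\ge\lambda^{2-\eta/3}$ for small FM clusters. These factors multiply, because (4) is additive.

Put $\tau=\lceil100\log\lambda^{-1}\rceil$ and $t_*=\lceil\lambda^{-2+\eta/4}\rceil$. Divide space-time into blocks of side $\rho+3$ and duration $t_*$. A block is *defective* if one of the following occurs within five blocks of it:

- (a) an opening or closing vertex;
- (b) two link vertices touching one dimer within time $2\tau$;
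- (c) a dimer disagreeing throughout an integer interval of length $\tau$;
- (d) an FM cluster disagreeing throughout the duration of a block.

A prescribed vertex contributes its intensity times an inserted $X_b$ or $N_b$, which has norm one. Take a union bound over defects, and bound each resulting operator product by its norms. Well-separated defective blocks then obey (3), with weight

$$\vartheta\le C(\rho+3)^d\big(\lambda^2\tau t_*+t_*e^{-\tau/20}+e^{-\lambda^{2-\eta/3}t_*}\big)=\lambda^{\eta/4-o(1)} .$$

If a path meets a block and moves more than three blocks away, that block is defective. To see this, erase loops from the path and suppose (a)–(c) are absent. A visit to a dimer then spans a time below $\tau+2$ and meets at most one link vertex. So dimers occur only at the ends of the path, and the rest lies in one small FM cluster. The path cannot move three blocks in space. It must do so in time, which forces (d).

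A $k$-crossing with $k\le1$ thus yields a self-avoiding chain of $N=\lfloor L_k/(\rho+3)\rfloor-1$ adjacent defective blocks. There are at most $C^N$ such chains, and each has $N/C$ well-separated blocks. All defects lie in the domain of the crossing. The weight is at most $C^N\vartheta^{N/C}\le e^{-2L_k}$, because $\log\vartheta^{-1}\gg\rho$. ∎

At larger scales we must control bad regions. The next lemma shows that a region surrounded by good cells can be treated as if it were isolated.

**Lemma 4.** *Assume $(\mathrm P_j)$. Let $A$ be determined by two histories on a cube $S$ during an interval $I$, and let all cells at distance $2L_j$ from $S$ be $j$-good. Put $W=S^{+5L_j}$. Let $\|A\|_W$ be the norm of the evolution matrix of two replicas of $H_W$ over $I$, restricted to histories in $A$. Give $A$ the domain $W\times I^{+2T_j}$. Then such events, jointly with the crossings in $(\mathrm P_j)$, have weights*

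$$w(A)=C|W||I|\,u_j+C^{|W|}\|A\|_W .\tag{5}$$

*Proof.* Take an admissible family. For each such $A$, concerning replicas 1 and 2, add two new replicas 3 and 4 of $H_W$. They run during $I^{+2T_j}$, starting and ending in a nonnegative ground state. This does not change the mass of the family.

Consider swapping $S$ during $I$ between replicas 1 and 3, and between 2 and 4. There are two alternatives.

In the first, a cluster involved reaches distance $2L_j$ from $S$. Then one of $C|W||I|$ $j$-crossings from good cells occurs, for the pair $(1,3)$ or $(2,4)$. Its domain lies within that of $A$.

In the second, both swaps stay inside $S^{+2L_j}$. Fix the four sets of sites exchanged at the ends of $I$, in at most $C^{|W|}$ ways, and perform the swaps. This map is injective, preserves weights, and leaves all other domains untouched. Its image lies in the network with the four matrices $F_U$ inserted, and $A$ now holds for replicas 3 and 4. Drop all other restrictions on the image. The evolution of 3 and 4 over $I$ is then $\|A\|_W$ times an insertion. Their evolution before and after $I$ is an insertion too.

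Once an alternative is chosen for every $A$, only an admissible family of $j$-crossings remains. Apply $(\mathrm P_j)$ and sum over the choices. ∎

Let $V(Z,I)$ be the event that a path within a cube $Z$ joins the two ends of the interval $I$. It is determined by the histories on $Z^{+1}$.

**Lemma 5.** *Assume $(\mathrm P_{k-1})$. Let $x$ be $(k+1)$-good, and let $Z$ be a $k$-cube meeting $B(x,L_{k+1})$. For $|I|=T_k$ and $W=Z^{+(5L_k+1)}$,*

$$\|V(Z,I)\|_W\le\exp(-L_k^{d+1}).$$

*Proof.* Put $\ell=L_{k-1}$ and $\theta=\lceil e^{\ell/2}\rceil$. We show that $V=V(Z,[-2\theta,2\theta])$ satisfies

$$\|V\|_W\le1-\exp(-\ell^{2d+1}).\tag{6}$$

This suffices: a path crossing $I$ crosses each of $\lfloor T_k/4\theta\rfloor$ consecutive subintervals, and $T_k=2^{\ell^{4d}}$.

Take two replicas of $H_W$ with arbitrary nonnegative unit boundary vectors. We may assume $\mu(V)\ge1/2$. Let $Y_1,Y_2,\dots$ be the $(k-1)$-cubes meeting $Z$. Clusters now refer to the window $[-\theta,\theta]$. We discard three sets of histories.

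(i) A $(k-1)$-crossing starts from a $(k-1)$-good cell of $Z^{+C\ell}$ during the window. This has mass at most $CL_k^d\theta e^{-\ell}$.

(ii) A cluster contained in some $Y_i$ has nonzero charge. Call this event $A_i$, and apply Lemma 4 with $j=k-1$, $S=Y_i^{+1}$ and $W_i=S^{+5\ell}$. For two replicas of $H_{W_i}$, either one already has $M\ne M_0$, or swapping the charged cluster produces $M\ne M_0$. Sum over the two end sets of that cluster and use (G2). This gives

$$\|A_i\|_{W_i}\le C^{\ell^d}\exp(-2\theta e^{-\ell/4}).$$

By (5), $\mu(A_i)$ tends to zero as $\ell\to\infty$.

(iii) A vertex touches some $Y_i$ during $(0,\delta)$. With $\delta=\ell^{-d}/C$, this has mass at most $1/10$.

The remaining histories have mass at least $1/4$. Call a cluster *spanning* if it joins the times $-\theta$ and $\theta$. By (i), a spanning cluster visits no good cell of $Z^{+C\ell}$. So if it meets $Z$ or some $Y_i$, it lies inside a single $Y_i$. By (ii), it is neutral.

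We cut these clusters by adding vertices during $(0,\delta)$. Choose two segments of opposite charge in one such cluster. They are connected by bonds inside $Y_i$. Move one next to the other by successive twins, each with one vertex in each replica. Then add a plain exchange in replica 1, which makes both sites inactive. Repeat until no segment of these clusters is left. Finally, perform the same operations in reverse order, which restores the spins by time $\delta$.

Other clusters are carried along by the twins and then returned. They touch no new single vertex, so their connections are unchanged. The treated clusters are absent at the middle of the sequence. Hence the new history is not in $V$.

We added $N\le C\ell^{2d}$ vertices, each of intensity at least $\lambda^2$, without changing the field weight. Deleting them recovers the old history. Integrating over their ordered times gives

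$$\mu(V^c)\ge\tfrac14\min_{N\le C\ell^{2d}}\frac{(\lambda^2\delta)^N}{N!}\ge\exp(-\ell^{2d+1}),$$

where we used $\ell\ge\log^4\lambda^{-1}$. The total mass is at most one, so (6) follows. ∎

We can now derive $(\mathrm P_{k+1})$ from $(\mathrm P_{k-1})$ and $(\mathrm P_k)$. By Lemmas 4 and 5, the events $V(Z,I)$ of Lemma 5 have weights $T_k^2u_k$, jointly with the $k$-crossings.

Consider a $(k+1)$-crossing with data $(x,n,D)$, where $x$ is $(k+1)$-good. Put $r=L_{k+1}$ and $v=L_k+2\sqrt{L_k}+1$. Stop the path when it first reaches distance $r$, or one of the times $n\pm10rT_k$. In each case we extract $N=\lfloor r/v\rfloor-C$ events with disjoint domains.

Suppose it reaches distance $r$. Consider the spheres around $x$ of radii $jv$, with $1\le j<\lfloor r/v\rfloor$. At most $C$ of them meet a $k$-cube. For each other sphere, the part of the path after its last visit is a $k$-crossing from a good cell, within $D\cap B(x,r)\cap\{y:|y-x|\ge jv\}$. The domains lie in disjoint shells.

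Suppose instead it reaches time $n+10rT_k$; the other sign is symmetric. For $1\le j\le N$, a subpath crosses $I_j=[n+10jT_k,\,n+(10j+1)T_k]$ while staying in that interval. If the subpath visits a $k$-good cell, the path continues from there as a $k$-crossing within $D\cap B(x,r)$. Otherwise it stays in one $k$-cube $Z$, and $V(Z,I_j)$ occurs. The domains are disjoint in time.

All extracted domains lie in the domain of the original crossing. Each extracted event can be chosen in at most $Cr^{d+1}T_k\le T_k^2$ ways. Applying this to every member of an admissible family gives the weight

$$3\,(T_k^4u_k)^N\le\exp\big[-(\gamma_k-CL_k^{-1/2})\,r\big].\tag{7}$$

We set $\gamma_{k+1}=\gamma_k-CL_k^{-1/2}$. Since $L_0$ is large, $\gamma_k\ge1$ for all $k$, and the induction is complete.

*Proof of Theorem 1.* Let $R_x=L_{k_0+1}$, where $k_0$ is the least index such that $B(x,L_{k+2})$ has no $k$-bad cell for any $k\ge k_0$. By Lemma 1, this condition fails at scale $k$ with probability at most $CL_{k+2}^{-3d}$. That gives the tail of $R_x$.

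Given $r\ge R_x$, choose $k$ with $L_{k+1}\le r<L_{k+2}$, and put $T=10rT_k$. Run the two samples on $[-2T,2T]$, with boundary vectors $\psi\otimes\psi'$. The difference in (2) is the amplitude of $(O_{(1)}-O_{(2)})\,O'_{(1)}$ placed at time zero.

Regard $O$ as a single vertex, joining all active segments that end on it. Suppose its cluster reaches neither distance $r$ from $x$ nor the times $\pm T$. Swapping the cluster moves $O$ to the other replica and changes no other factor. These histories cancel.

In the remaining histories, replace the entries of $O,O',\psi,\psi'$ by their absolute values. The operator norms grow by at most $2^n$ and $2^{n'}$, so after normalization we have two networks. A path runs from $B(x,r/4)$ at time zero to distance $r$ or time $\pm T$.

Repeat the extraction that led to (7), using only spheres of radius above $r/3$. There are no $k$-bad cells, and the extracted domains avoid both operators. Each network contributes at most $3(T_k^4u_k)^{2r/(3v)-C}\le e^{-r/2}$. This proves (2). ∎

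Exponential decay alone would also describe a gapped plateau. We now show that there is none. Let $e(h)$ be the ground-state energy per site and $m_u=-e'(h)$ the magnetization.

**Theorem 2.** *In the planar model with $0<p<1$, the magnetization is strictly increasing on $(0,2J')$ and jumps at a dense set of fields. At every such $h$, the difference between the two lowest levels of $H_{B(0,r)}$, counted with multiplicity, almost surely tends to zero as $r\to\infty$.*

*Proof.* Vertical chains of $n$ FMs, surrounded by vacancies, occur with positive density for every $n$. Each is an open Heisenberg chain with coupling $\lambda$.

We use the Bethe-ansatz result that the magnetization of the infinite chain is strictly increasing for $0<h<2\lambda$ [15]. It implies that the level crossings of finite chains are dense there. Otherwise all their energies, and hence the limiting energy per site, would be affine on some interval. Each level crossing gives a kink in $e(h)$, because the energy of the rest of the system is concave. This proves the first claim. A similar mechanism operates in quantum percolation [16].

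For the gap, we show that the lowest energy $E_n(M)$ of a chain in sector $M$ is convex in $M$. Write the zero-field Trotterized sector trace $Z(M)$, with time step $\delta$, in terms of heights, the partial sums of $2S_i^z$. The left and right boundary heights are $0$ and $2M$.

Suppose a gate changes a height from $f$ to $f'$, between neighboring heights $g$ and $g'$. Its weight is proportional to

$$c^{-|g-g'|/2}\,(1-1/c)^{|f-f'|/2},\qquad c=(1+e^{\delta\lambda})/2 .$$

Both factors decrease exponentially with a height difference. So the total weight satisfies $w(a)w(b)\le w(a\vee b)w(a\wedge b)$ for pointwise maxima and minima, as is known for six-vertex heights [17]. The four functions theorem [18] extends this inequality from configurations to sums over sets of configurations.

Apply it to the boundary heights $(0,2M+2)$ and $(2,2M)$. Their maximum and minimum both describe sector $M$, so $Z(M+1)Z(M-1)\le Z(M)^2$. The Trotter and zero-temperature limits give convexity.

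Consequently a chain's gap is at most the distance from $h$ to its nearest level crossing. Large samples contain chains for which this distance is arbitrarily small. ∎

The growth of the magnetization is not confined to detached pieces. When an infinite cluster exists, chains of any length $n$ hang from it by one bond with positive density. Cutting that bond changes the energy by $O(\lambda)$ per chain. The second difference of the chain energy over any interval in $(0,2\lambda)$ is negative and of order $n$. Taking $n$ large shows that the infinite cluster's own magnetization is also strictly increasing.

The pseudo-plateaus follow from the same estimates. Let $e_0(h)$ and $m_0(h)$ be the energy and magnetization per site with all links removed. Thus $m_0$ is the staircase of independent FM clusters, whose largest steps were analyzed in Ref. [4]. The proof of Lemma 2, applied to all atoms, gives $e_0-C\lambda^2\le e\le e_0$. By concavity, for $0<\delta\le h\le\frac12-\delta$,

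$$m_0(h-\delta)-C\lambda^2/\delta\;\le\;m_u(h)\;\le\;m_0(h+\delta)+C\lambda^2/\delta .\tag{8}$$

Choosing $\delta=\lambda^{3/2}$, the magnetization curve as a function of $h/J'$ lies within $O(\lambda^{1/2})$ of this staircase. By Theorem 2, none of its treads below $2J'$ is exactly flat.

Together, the two theorems establish the DFM phase of the planar model. For all but a fraction $O(\lambda^{1-\eta})$ of the fields in $(0,2J')$, the ground state is unique, exponentially clustering and gapless, and the magnetization has no plateau. Some exceptional fields are unavoidable, since uniqueness fails at the level crossings of isolated clusters. We do not decide whether order survives anywhere in $\mathcal E$, including at $h=0$. Nor do we obtain critical exponents or a pointwise lower bound on the susceptibility. The constant $\lambda_0$ is small and not optimized: the proof covers the dilution $p=1/8$ of Ref. [2], but not its coupling ratio $1/4$.

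For experiments, the results show that the phase needs no tuning of the dilution and occurs in three dimensions as well as two, in the sense of Theorem 1. They also restrict any field-induced or impurity-induced order below $h=J/2$ to windows whose total width is essentially at most $J'^2/J$. In strongly dimerized compounds, neutron scattering should therefore find no transverse Bragg peak over nearly all of the range in which the free moments are being polarized.

**References**

[1] E. F. Shender and S. A. Kivelson, Phys. Rev. Lett. **66**, 2384 (1991); M. Sigrist and A. Furusaki, J. Phys. Soc. Jpn. **65**, 2385 (1996).

[2] R. Yu, T. Roscilde and S. Haas, arXiv:cond-mat/0611615; see also T. Roscilde, Phys. Rev. B **74**, 144418 (2006).

[3] M. P. A. Fisher *et al.*, Phys. Rev. B **40**, 546 (1989).

[4] R. Yu, O. Nohadani, S. Haas and T. Roscilde, arXiv:1006.2474.

[5] R. Yu *et al.*, Nature **489**, 379 (2012).

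[6] Y. Rabahi, I. Balog and A. Rançon, arXiv:2612.18504.

[7] L. Pollet, C. R. Physique **14**, 712 (2013); V. Gurarie *et al.*, arXiv:0909.4593.

[8] A. Klein and J. F. Perez, Commun. Math. Phys. **128**, 99 (1990); R. Seiringer and S. Warzel, New J. Phys. **18**, 035002 (2016); A. Elgart and A. Klein, arXiv:2210.14873.

[9] M. Campanino, A. Klein and J. F. Perez, Commun. Math. Phys. **135**, 499 (1991); A. Klein, Ann. Probab. **22**, 1227 (1994).

[10] C. Yin and A. Lucas, arXiv:2603.13212.

[11] J. van den Berg, Commun. Math. Phys. **152**, 161 (1993).

[12] A. Adhikari, J. Henheik, M. Lemm and T. Wessel, arXiv:2508.15907.

[13] B. Tóth, Lett. Math. Phys. **28**, 75 (1993); M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

[14] E. Hopf, J. Math. Mech. **12**, 683 (1963).

[15] R. B. Griffiths, Phys. Rev. **133**, A768 (1964); C. N. Yang and C. P. Yang, Phys. Rev. **150**, 327 (1966).

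[16] J. T. Chayes *et al.*, J. Phys. A **19**, L1173 (1986).

[17] H. Duminil-Copin, A. Karrila, I. Manolescu and M. Oulamara, arXiv:2012.13750.

[18] R. Ahlswede and D. E. Daykin, Z. Wahrsch. Verw. Gebiete **43**, 183 (1978).
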